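# Extreme values of Rankin–Selberg $L$-functions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We show that the limits on packing points on spheres force $L$-functions to take large values. This gives central values of Bondarenko–Seip size in families of arbitrarily large degree. Write $\log_j$ for the $j$-fold iterated logarithm, and put

$$\mathcal B(x)=\sqrt{\frac{\log x\,\log_3x}{\log_2x}}.$$

Let $\mathcal F_n(T)$ be the set of cuspidal representations of $GL_n$ over $\mathbb Q$ generated by even Hecke–Maass forms for $SL_n(\mathbb Z)$ whose archimedean parameter $i\mu$ has $\mu\in\mathbb R^n$ and $\|\mu\|<T$.

**Theorem 1.** *Fix $n\ge3$ and $\epsilon>0$. As $T\to\infty$, for all but $o(|\mathcal F_n(T)|)$ of the $\pi\in\mathcal F_n(T)$ there is a $\pi'\ne\pi$ in $\mathcal F_n(T)$ with*

$$|L(\tfrac12,\pi\times\tilde\pi')|\ge\exp\Big(\Big(\sqrt{\tfrac{n(n-1)}2}-\epsilon\Big)\mathcal B(T)\Big).$$

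All our results are unconditional. In particular, the Ramanujan conjecture is not assumed.

Soundararajan's resonance method [23] gives values of size $\exp(c\sqrt{\log T/\log_2T})$ for $\zeta(\frac12+it)$, for quadratic Dirichlet $L$-functions, and for cusp forms of large weight. Bondarenko and Seip [6], building on Aistleitner [1], found that $|\zeta(\frac12+it)|$ reaches $\exp(c\mathcal B(T))$ for some $t\le T$. De la Bretèche and Tenenbaum [7] obtained $c=\sqrt2+o(1)$, and also treated Dirichlet characters to a prime modulus. The same size is known for Dedekind zeta functions [5] and, on GRH, for quadratic characters [10]. See [24] for the Rankin–Selberg square of a fixed form in the $t$-aspect.

The works that reach the size $\exp(c\mathcal B)$ all average over characters, and there is a reason for this. The Bondarenko–Seip resonator involves integers larger than every fixed power of $T$, so its off-diagonal terms cannot be evaluated. For characters these terms are non-negative, or are controlled by GRH. For the cusp forms on $GL_n$ with $n\ge2$, the trace formula gives neither their size nor their sign. As far as we know, no such family has been taken beyond the order of magnitude in [23].

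Our idea is to regard $L(\frac12,\pi\times\tilde\pi')$ as a matrix indexed by $\pi$ and $\pi'$. Once it is multiplied by its gamma factor and corrected on the diagonal, this matrix is positive semi-definite. The Hecke eigenvalues of $\pi$ at a short block of primes determine a point on a sphere. We resonate with polynomials in the inner products of these points, using the polynomials behind the Kabatiansky–Levenshtein bound for spherical codes. We cannot evaluate either of the two resulting moments, but positivity compares them directly. The trace formula enters only to count forms and to find the typical size of $\sum_{p\le u}|\lambda_\pi(p)|^2$, and this involves two primes at a time.

Next let $H_k$ be the set of normalized Hecke eigenforms among the cusp forms of weight $k$ for $SL_2(\mathbb Z)$.

**Theorem 2.** *Fix $\epsilon>0$. As the even integer $k$ tends to infinity, for all but $o(k)$ of the $f\in H_k$ there is a $g\neq f$ in $H_k$ with*

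$$L(\tfrac12,f\times g)\ge\exp\big((\sqrt2-\epsilon)\mathcal B(k)\big).$$

If we may move a bounded distance along the critical line, the family need not have any structure. We ask only that each member satisfy a prime number theorem

$$\Big|\sum_{p\le u}\big(|\lambda_\pi(p)|^2-1\big)\Big|\le\delta\frac u{\log u}\tag1$$

in a short range of $u$. Cuspidal representations are always taken to be unitary, with central character trivial on the positive reals.

**Theorem 3.** *Given $n\ge1$, $A>0$ and $\epsilon>0$, there are $\delta>0$ and $t_1$ such that the following holds for large $M$. Let $\mathcal F$ be any set of $M$ cuspidal representations of $GL_n$ over $\mathbb Q$. Suppose that each has analytic conductor at most $M^A$ and satisfies (1) for $\log M\le u\le(\log M)^2$. Then there are distinct $\pi,\pi'\in\mathcal F$ and a real $t$ with $|t|\le t_1$ such that*

$$|L(\tfrac12+it,\pi\times\tilde\pi')|\ge\exp\big((\sqrt2-\epsilon)\mathcal B(M)\big).$$

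*If the members of $\mathcal F$ are self-dual, then $\sqrt2$ may be replaced by $2$.*

Thus the best known bound for the zeta function, including its constant, holds among the pairs from any such set of $M$ forms. Here is an example from a thin family.

**Corollary.** *Let $E_a$ be the elliptic curve $y^2=x(x-1)(x-a)$. For large $X$ there are non-isogenous curves $E_a$, $E_b$ with integers $2\le a,b\le X$, and a real $t\ll_\epsilon1$, such that*

$$|L(\tfrac12+it,E_a\times E_b)|\ge\exp\big((2-\epsilon)\mathcal B(X)\big).$$

Several ingredients come from earlier work. The linear programming bound on spheres is due to Delsarte, Goethals and Seidel [11] and to Kabatiansky and Levenshtein [15]. We use it in the eigenvector form of Barg and Nogin [3]. Codes in products of spheres were studied in [2]. Fouvry, Kowalski and Michel [13] used spherical codes in the opposite direction, to count sheaves. The positivity of the matrix of Rankin–Selberg coefficients was established by Lichtman and Pascadi [18], who applied it to density theorems. The pairs in Theorem 1 have nearly equal archimedean parameters, and Blomer [4] bounded the second moment over such pairs.

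We fall short of the size $\exp(c\sqrt{\log T\log_2T})$ conjectured by Farmer, Gonek and Hughes [12]. We do not improve the known bounds for $\zeta$ or for a single $L(\frac12,f)$, and we obtain no small values. The proof does show where the shape of $\mathcal B$ comes from. To guarantee an inner product $\theta$ among $M$ unit vectors in $\mathbb R^d$, the Kabatiansky–Levenshtein bound needs $\log M$ of order $\theta^2d\log(1/\theta)$, while for random vectors $\theta^2d$ is enough. This logarithm, a long-standing gap in coding theory, is the factor $j\eta$ in (5) below.

## 2. A resonator on a product of spheres

A *kernel* on a finite set $\mathcal F$ is a complex function on $\mathcal F\times\mathcal F$. Products of kernels are taken pointwise, and $1$ is the constant kernel. We write $K\succeq K'$ if the matrix $K-K'$ is Hermitian and positive semi-definite, and we put

$$\Sigma(K)=\sum_{\pi,\pi'\in\mathcal F}K(\pi,\pi').$$

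The kernels $K\succeq0$ are closed under sums, limits, complex conjugation and, by Schur's theorem, products. Each has $\Sigma(K)\ge0$. We use these facts freely.

When $\mathcal F$ consists of cuspidal representations of $GL_n$, define kernels $a_m$ by

$$L(s,\pi\times\tilde\pi')=\sum_{m\ge1}a_m(\pi,\pi')m^{-s}.$$

Our three theorems follow from the next result.

**Theorem 2.1.** *For each $\epsilon>0$ there is a $\delta>0$ such that the following holds for large $N$, with $Y=\exp(N^{3/4})$. Let $\mathcal F$ be a non-empty finite set of cuspidal representations of $GL_n$, each satisfying (1) for $2N\le u\le N^2$. Let $G\succeq0$ be a kernel whose entries have real part at least $\frac12$. Let $D$ be a kernel with*

$$D\succeq G\sum_{m\le Y}\frac{a_m}{\sqrt m},\qquad\text{and}\qquad D(\pi,\pi)\le\frac{|\mathcal F|}{e^NY}\quad\text{for all }\pi\in\mathcal F.\tag2$$

*Then there are distinct $\pi,\pi'\in\mathcal F$ with*

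$$|D(\pi,\pi')|\ge\exp\big((\sqrt2-\epsilon)\mathcal B(e^N)\big).$$

*If the members of $\mathcal F$ are self-dual, there are distinct $\pi,\pi'\in\mathcal F$ with*

$$\operatorname{Re}D(\pi,\pi')\ge\exp\big((2-\epsilon)\mathcal B(e^N)\big).$$

We begin with the arithmetic positivity. It is a slightly more precise form of the one in [18], so we include the proof.

**Lemma 2.2.** *Write $\log L(s,\pi\times\tilde\pi')=\sum_{p}\sum_{h\ge1}b_{p^h}(\pi,\pi')p^{-hs}$. Then*

$$b_{p^h}\succeq0,\qquad b_p\succeq\big(\lambda_\pi(p)\overline{\lambda_{\pi'}(p)}\big)_{\pi,\pi'}.$$

*Moreover $a_m\succeq0$, and $|a_m(\pi,\pi')|\le m\,d_{n^2}(m)$.*

*Proof.* We use the description of the local factors in [14]; see also the Appendix to [20]. Choose one unitary supercuspidal representation $\rho$ from each class modulo unramified twists, with the trivial character representing its own class. Let $r(\rho)$ be the number of unramified characters whose twist fixes $\rho$.

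The component $\pi_p$ is induced from representations $\mathrm{St}(\rho_i,c_i)\otimes|\det|^{z_i}$. Here $\mathrm{St}(\rho,c)$ is the unitary generalized Steinberg representation attached to a segment of length $c$, and $|\operatorname{Re}z_i|<\frac12$. Since $\tilde\pi'_p$ is the complex conjugate of $\pi'_p$, the Euler factor of $L(s,\pi\times\tilde\pi')$ at $p$ is

$$\prod_{\rho_i=\rho'_j}\ \prod_{\nu=1}^{\min(c_i,c'_j)}\Big(1-p^{-r(\rho_i)\left(s+z_i+\overline{z'_j}+\frac{c_i+c'_j}2-\nu\right)}\Big)^{-1}.$$

This has at most $n^2$ local roots, each of modulus at most $p$, which gives the bound on $|a_m|$. Its logarithm is

$$\sum_\rho\sum_{\nu\ge1}\sum_{h\ge1}\frac{U_{\rho,\nu,h}(\pi)\,\overline{U_{\rho,\nu,h}(\pi')}}{h\,p^{r(\rho)hs}},\qquad U_{\rho,\nu,h}(\pi)=\sum_{\rho_i=\rho,\ c_i\ge\nu}p^{-r(\rho)h\left(z_i+\frac{c_i-\nu}2\right)}.$$

Every numerator is a kernel $\succeq0$. For $\rho$ trivial and $\nu=h=1$ we have $U_{\rho,\nu,h}(\pi)=\lambda_\pi(p)$. This proves the claims about $b_{p^h}$ and $b_p$, and exponentiating gives $a_m\succeq0$. $\square$

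Next we build the resonator on one sphere.

**Lemma 2.3.** *Let $d\ge3$ and $1\le k\le d$. There are a real polynomial $R$ and a number $\theta>0$ with*

$$R(1)^2\le\binom{d+k}k,\qquad\theta\ge2\sqrt{\frac kd}\,\Big(1-O\Big(\frac1{\sqrt k}+\frac kd\Big)\Big),$$

*such that the Gram kernel $Z$ of any finite collection of unit vectors in $\mathbb R^d$ satisfies*

$$R(Z)\succeq0,\qquad R(Z)^2\succeq1,\qquad(Z-\theta)R(Z)\succeq0.$$

*Proof.* Let $Q_0=1,Q_1,\dots$ be the orthonormal polynomials, with positive leading coefficients, for the probability measure on $[-1,1]$ proportional to $(1-z^2)^{(d-3)/2}dz$. The addition formula for spherical harmonics shows that $Q_l(Z)\succeq0$. It also shows that $Q_l(1)^2$ is the dimension of the space of harmonics of degree $l$. Further, with $\alpha_0=0$,

$$zQ_l=\alpha_{l+1}Q_{l+1}+\alpha_lQ_{l-1},\qquad\alpha_l=\sqrt{\frac{l(l+d-3)}{(2l+d-2)(2l+d-4)}}\quad(l\ge1).$$

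Consider the symmetric tridiagonal matrix of size $k+1$ with zero diagonal and off-diagonal entries $\alpha_1,\dots,\alpha_k$. Let $\theta$ be its largest eigenvalue. By the Perron–Frobenius theorem, $\theta$ has a unit eigenvector $(r_0,\dots,r_k)$ with non-negative entries. Put $R=\sum_{l\le k}r_lQ_l$. Then $R(Z)\succeq0$, and

$$(Z-\theta)R(Z)=r_k\alpha_{k+1}Q_{k+1}(Z)\succeq0.$$

Since $R(Z)^2\succeq0$ for every $Z$, Schoenberg's theorem [21] shows that $R^2$ is a non-negative combination of the $Q_l$. The coefficient of $Q_0$ is $\sum r_l^2=1$, so $R(Z)^2\succeq1$.

By Cauchy's inequality, $R(1)^2\le\sum_{l\le k}Q_l(1)^2$. This is at most $\binom{d+k}k$, the dimension of the space of polynomials of degree at most $k$ in $d$ variables.

Finally, let $w=\lfloor\sqrt k\rfloor$, and test the matrix on the indicator vector of the last $w+1$ coordinates. This gives $\theta\ge\frac{2w}{w+1}\min_{k-w<l\le k}\alpha_l$. The bound on $\theta$ follows, because $\alpha_l^2\ge l(d-2)/(d+2k)^2$ for $1\le l\le k$. $\square$

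We now take one sphere for each block of primes. Put $\kappa=1$ if all members of $\mathcal F$ are self-dual, so that every $\lambda_\pi(p)$ is real. Otherwise put $\kappa=2$.

**Proposition 2.4.** *For each $\epsilon>0$ there is a $\delta>0$ such that the following holds for large $N$. Suppose that every $\pi\in\mathcal F$ satisfies (1) for $2N\le u\le N^2$. Then there is a set $\mathcal P$ of primes below $N^2$ such that the kernel*

$$P(\pi,\pi')=\sum_{p\in\mathcal P}\frac{\lambda_\pi(p)\overline{\lambda_{\pi'}(p)}}{\sqrt p}$$

*has entries of modulus at most $N^{3/5}$. There is also a kernel $W\succeq1$, with non-negative entries and with $W(\pi,\pi)\le e^N$, such that*

$$\Sigma(W\operatorname{Re}P)\ge V\,\Sigma(W),\qquad V=\Big(\frac2{\sqrt\kappa}-\frac\epsilon2\Big)\mathcal B(e^N).\tag3$$

*Proof.* Let $\eta>0$ be small in terms of $\epsilon$, and take $\delta=\eta^2$. The constants implied by $O(\eta)$ are absolute, and $o(1)$ refers to $N\to\infty$ with $\eta$ fixed. Let $j$ run over the integers with

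$$\log_2N\le j\eta\le\frac{\log N}{\log_2N},$$

and put $H=\sum_j1/j=(1+o(1))\log_2N$. Let $u_j=Ne^{j\eta}$. Let $\mathcal P_j$ be the set of primes in $(u_j,u_{j+1}]$, and let $\mathcal P$ be the union of these sets. Since $u_j=N^{1+o(1)}$, the prime number theorem gives

$$n_j:=|\mathcal P_j|=(1+O(\eta))\frac{\eta u_j}{\log N}.$$

Regard $(\lambda_\pi(p)p^{-1/4})_{p\in\mathcal P_j}$ as a vector in real Euclidean space of dimension $d_j=\kappa n_j$, and let $\ell_j(\pi)$ be its length. By (1),

$$\ell_j(\pi)^2=(1+O(\eta))\frac{n_j}{\sqrt{u_j}}.\tag4$$

Hence $|P(\pi,\pi')|\le\sum_j\ell_j(\pi)\ell_j(\pi')\le N^{1/2+o(1)}$. If $Z_j$ is the Gram kernel of the corresponding unit vectors, then

$$\operatorname{Re}P(\pi,\pi')=\sum_j\ell_j(\pi)\ell_j(\pi')Z_j(\pi,\pi').$$

Choose the degrees

$$k_j=\Big\lfloor\frac{(1-\eta)N}{\eta Hj^2}\Big\rfloor.$$

Uniformly in $j$ we have $k_j\to\infty$ and $d_j/k_j\asymp_\eta e^{j\eta}j^2H/\log N\to\infty$. Let $R_j$ and $\theta_j$ be given by Lemma 2.3 with $d=d_j$ and $k=k_j$, and put

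$$W=\prod_jR_j(Z_j)^2.$$

Then $W\succeq1$, and the entries of $W$ are non-negative. On the diagonal,

$$\log W(\pi,\pi)\le\sum_jk_j\log\frac{e(d_j+k_j)}{k_j}\le(1+o(1))\sum_jk_j\,j\eta\le N.\tag5$$

By Lemma 2.3 we have $(Z_j-\theta_j)W\succeq0$. Multiply this by the kernel $\ell_j(\pi)\ell_j(\pi')$, which is also $\succeq0$, and sum the entries. Since $W$ has non-negative entries, we get

$$\sum_{\pi,\pi'}\ell_j(\pi)\ell_j(\pi')Z_jW\ge\theta_j\sum_{\pi,\pi'}\ell_j(\pi)\ell_j(\pi')W\ge\theta_j\Big(\min_\pi\ell_j(\pi)^2\Big)\Sigma(W).$$

By (4) and Lemma 2.3,

$$\theta_j\min_\pi\ell_j(\pi)^2\ge(2-O(\eta))\sqrt{\frac{k_jn_j}{\kappa u_j}}\ge\frac{2-O(\eta)}j\sqrt{\frac N{\kappa H\log N}}.$$

The sum of the right side over $j$ is $(2-O(\eta))\sqrt{NH/(\kappa\log N)}$. As $\mathcal B(e^N)=\sqrt{N\log_2N/\log N}$, this proves (3). $\square$

*Proof of Theorem 2.1.* We may assume that $\epsilon<1$. Take $P$, $W$ and $V$ from Proposition 2.4, and put

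$$E=\sum_{0\le l\le N^{2/3}}\frac{P^l}{l!}\succeq0.$$

Since $|P|\le N^{3/5}$, the omitted terms of the exponential series contribute $O(e^{-N^{2/3}})$, while $|e^P|\ge e^{-N^{3/5}}$. Thus $E=(1+o(1))e^P$, uniformly in the entries.

By Lemma 2.2, the series $\sum a_mm^{-s}$ is the product of

$$\exp\Big(\sum_{p\in\mathcal P}\frac{\lambda_\pi(p)\overline{\lambda_{\pi'}(p)}}{p^s}\Big)=\sum_m\frac{e_m(\pi,\pi')}{m^s}$$

and a Dirichlet series with constant term $1$ and all coefficients $\succeq0$. Therefore $a_m\succeq e_m\succeq0$. Now $E$ is the sum of $e_m/\sqrt m$ over the products $m$ of at most $N^{2/3}$ primes from $\mathcal P$, and all such $m$ are below $Y$. Hence (2) gives $D\succeq GE$.

Put $S_i=\Sigma(|E|^iW)$ for $i=0,1,2$. Multiply the relation $D\succeq GE$ by $\overline EW\succeq0$ and sum the entries. Both sums are real, and we obtain

$$\Sigma(D\overline EW)\ge\Sigma(G|E|^2W)\ge\tfrac12S_2.\tag6$$

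Jensen's inequality and (3) give $S_1\ge\frac12e^VS_0$. Cauchy's inequality then gives $S_2\ge S_1^2/S_0\ge\frac12e^VS_1$. Also $S_0\ge|\mathcal F|^2$, because $W\succeq1$.

By (2), the terms $\pi=\pi'$ on the left of (6) contribute at most

$$|\mathcal F|\cdot\frac{|\mathcal F|}{e^NY}\cdot e^{N^{3/5}}e^N\le|\mathcal F|^2\le S_1.$$

Therefore

$$\sum_{\pi\ne\pi'}(D\overline EW)(\pi,\pi')\ge\big(\tfrac14e^V-1\big)S_1.$$

It follows that $|D(\pi,\pi')|\ge\frac14e^V-1$ for some $\pi\neq\pi'$. In the self-dual case $E$ has positive real entries, so the same bound holds for $\operatorname{Re}D(\pi,\pi')$. $\square$

To verify (1) we use the following simple criterion.

**Lemma 2.5.** *Put $X_p=|\lambda_\pi(p)|^2-1$, where $\pi$ runs over a finite list of representations. Suppose that $X_p^2$ has mean $O(1)$ for all primes $p\le N^3$. Suppose also that $X_pX_q$ has mean $O(1/(pq))$ for all distinct odd primes $p,q\le N^3$. Then, for fixed $\delta>0$, all but a proportion $O_\delta(N^{-1/3})$ of the list satisfy (1) throughout $N\le u\le N^2$.*

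*Proof.* For $u\le N^3$, the sum $S(u)=\sum_{p\le u}X_p$ has mean square $O(u)$. Consider the inequalities

$$|S(v^2)|\le\frac{\delta v^2}{2\log(v^2)}\qquad\text{for all integers }\sqrt N-1\le v\le N+1.$$

By Chebyshev's inequality, they hold outside a proportion $\ll_\delta\sum_v(\log v)^2/v^2\ll N^{-1/3}$ of the list. If $v^2\le u\le(v+1)^2$, then $X_p\ge-1$ gives

$$S(v^2)-2v-1\le S(u)\le S((v+1)^2)+2v+1.$$

For large $N$ this yields (1). $\square$

## 3. Large central values on $GL_n$: Proof of Theorem 1

For $\pi,\pi'\in\mathcal F_n(T)$ with parameters $i\mu$ and $i\mu'$, put

$$\gamma(s)=\gamma(s;\pi,\pi')=\prod_{a,b=1}^n\Gamma_{\mathbb R}(s+i\mu_a-i\mu'_b),\qquad\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2).$$

Let $\Lambda(s;\pi,\pi')=\gamma(s)L(s,\pi\times\tilde\pi')$. We need the following standard facts (see [14], [20]). The Dirichlet series converges absolutely for $\operatorname{Re}s>1$. For $\pi\ne\pi'$, the function $\Lambda$ is entire and bounded in vertical strips. Since both representations are unramified at every place,

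$$\Lambda(s;\pi,\pi')=\Lambda(1-s;\pi',\pi).\tag7$$

The weights in the approximate functional equation depend on the pair $(\pi,\pi')$, so we need positivity at the archimedean place too.

**Lemma 3.1.** *For $x>0$ define the kernel*

$$G_x=\frac1{2\pi i}\int_{(1)}\gamma(\tfrac12+s)\,x^{-s}e^{s^2}\frac{ds}s.$$

*Then $G_x\succeq G_{x'}\succeq0$ whenever $x\le x'$.*

*Proof.* Fix $c>0$. We first show that

$$\mathcal K(\xi,\xi')=\prod_{a,b}\Gamma_{\mathbb R}(c+i\xi_a-i\xi'_b)$$

is positive semi-definite on every finite subset of $\mathbb R^n$. For $z>0$ and $\operatorname{Re}w=0$ we have

$$\log\frac{\Gamma(z+w)}{\Gamma(z)}=w\frac{\Gamma'}\Gamma(z)+\int_0^\infty(e^{-wv}-1+wv)\frac{e^{-zv}}{v(1-e^{-v})}\,dv.$$

Take $z=c/2$ and $w=i(\xi_a-\xi'_b)/2$, restrict the integral to $v\ge v_0$, and sum over $a$ and $b$. We find that $\mathcal K$ is the limit, as $v_0\to0$, of kernels

$$\exp\Big(c_0+ih(\xi)-ih(\xi')+\int_{v_0}^\infty F_v(\xi)\overline{F_v(\xi')}\,\frac{e^{-cv/2}}{v(1-e^{-v})}\,dv\Big).$$

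Here $F_v(\xi)=\sum_ae^{-i\xi_av/2}$, while the constant $c_0$ and the function $h$ are real and depend on $v_0$. Each of these kernels is $\succeq0$, and hence so is $\mathcal K$.

Adding $t$ to every coordinate of $\mu$ and $t'$ to every coordinate of $\mu'$ turns $\mathcal K(\mu,\mu')$ into $\gamma(c+it-it';\pi,\pi')$. So for any complex numbers $\beta_\pi$, the function

$$t\mapsto\sum_{\pi,\pi'}\beta_\pi\overline{\beta_{\pi'}}\,\gamma(c+it;\pi,\pi')$$

is positive definite. It is also continuous and integrable, so its Fourier transform is non-negative. This means that

$$\phi_y:=\frac1{2\pi i}\int_{(c)}\gamma(s)y^{-s}\,ds\succeq0\qquad\text{for all }y>0.$$

The kernel $\phi_y$ does not depend on $c>0$. By Mellin inversion,

$$G_x=\int_0^\infty\phi_y\,\Phi\Big(\frac yx\Big)\frac{dy}{\sqrt y},\qquad\Phi(y)=\frac1{2\pi i}\int_{(1)}y^se^{s^2}\frac{ds}s=\frac1{2\sqrt\pi}\int_{-\infty}^{\log y}e^{-v^2/4}\,dv.$$

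The Lemma follows, since $\Phi$ is positive and increasing. $\square$

Put $\varrho=n(n-1)/2$. We take $\epsilon$ small, and set

$$N=(\varrho/2-3\epsilon)\log T,\qquad Y=\exp(N^{3/4}).$$

Let $\delta$ be as in Theorem 2.1.

**Lemma 3.2.** *We have $|\mathcal F_n(T)|\asymp T^{\varrho+n-1}$. All but $o(|\mathcal F_n(T)|)$ members of $\mathcal F_n(T)$ satisfy (1) for $N\le u\le N^2$.*

*Proof.* We use Theorem 1.1 of Matz and Templier [19], which includes the first assertion. It also gives the following, with $A_0$ depending only on $n$. Let $\tau$ be the characteristic function of a compact subset of $GL_n(\mathbb A_f)$ that is bi-invariant under $GL_n(\widehat{\mathbb Z})$. Then the mean over $\mathcal F_n(T)$ of the eigenvalue of $\tau$ is

$$\sum_{z\in\mathbb Q_{>0}}\tau(zI)+O\big(\|\tau\|_1^{A_0}T^{-1/2}\big).$$

Let $T_p$ be the Hecke operator attached to $\operatorname{diag}(p,1,\dots,1)$. Its eigenvalue is $p^{(n-1)/2}\lambda_\pi(p)$, so $X_p$ is the eigenvalue of $\tau_p=p^{1-n}T_pT_p^*-1$. The operators $\tau_p^2$ and $\tau_p\tau_q$ are combinations of boundedly many double cosets. Their coefficients and volumes are bounded by a power of $pq$, and all these cosets have unit determinant. Hence, for $p,q\le N^3$, the mean eigenvalue of each operator is its value at the identity plus $O(T^{-1/3})$.

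The degree of $T_p$ is $1+p+\dots+p^{n-1}$, so $\tau_p(I)\ll1/p$. Thus $X_pX_q$ has mean $O(1/(pq))$ for $p\neq q$. The value of $\tau_p^2$ at the identity is the integral of $X_p^2$ against Plancherel measure. This is at most $n^4$, since that measure is supported on tempered representations. Now apply Lemma 2.5. $\square$

*Proof of Theorem 1.* Discard the $\pi$ that fail (1) somewhere in $[N,N^2]$, and those with $\|\mu\|<\sqrt T$. By Lemma 3.2 this removes $o(|\mathcal F_n(T)|)$ representations. Call a remaining $\pi$ *isolated* if

$$|L(\tfrac12,\pi\times\tilde\pi')|<\tfrac12\exp\big((\sqrt2-\epsilon)\mathcal B(e^N)\big)\qquad\text{for all }\pi'\in\mathcal F_n(T)\setminus\{\pi\}.$$

Since $\mathcal B(e^N)\sim\sqrt{\varrho/2-3\epsilon}\ \mathcal B(T)$ and $\epsilon$ is arbitrary, it suffices to show that only $o(T^{\varrho+n-1})$ representations are isolated.

Arrange the coordinates of each $\mu$ in decreasing order. The parameters lie in the hyperplane $\sum\mu_a=0$, and we cover them by $O((T\log^2T)^{n-1})$ cubes of side $(\log T)^{-2}$. It is enough to prove that each cube contains the parameters of fewer than $T^{\varrho-\epsilon}$ isolated representations. Suppose instead that the set $\mathcal F$ of isolated representations from some cube has $|\mathcal F|\ge T^{\varrho-\epsilon}$.

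Fix $\pi_0\in\mathcal F$, with parameter $i\mu^0$, and put

$$\gamma_0=\gamma(\tfrac12;\pi_0,\pi_0)>0,\qquad C=\prod_{a,b}(1+|\mu^0_a-\mu^0_b|).$$

The $n$ factors with $a=b$ equal $1$, so $\sqrt T\ll C\ll T^{2\varrho}$. For $\pi,\pi'\in\mathcal F$, Stirling's formula gives

$$\gamma(\tfrac12)=\gamma_0\Big(1+O\Big(\frac1{\log T}\Big)\Big),\qquad\gamma(\tfrac12+s)\ll\gamma_0\,C^{\operatorname{Re}s/2}e^{O(|s|)}\quad\big(-\tfrac14\le\operatorname{Re}s\le1\big).\tag8$$

Define kernels on $\mathcal F$ by

$$J=\frac1{2\pi i}\int_{(1)}\Lambda(\tfrac12+s;\pi,\pi')e^{s^2}\frac{ds}s=\sum_{m\ge1}\frac{a_mG_m}{\sqrt m},\qquad D=\frac{J+\overline J}{\gamma_0},\qquad G=\frac{G_Y}{\gamma_0}.$$

Lemmas 2.2 and 3.1 show that $J\succeq0$, that $G\succeq0$, and that

$$D\succeq\frac J{\gamma_0}\succeq G\sum_{m\le Y}\frac{a_m}{\sqrt m}.$$

In the definition of $G_Y$, move the line of integration to $\operatorname{Re}s=-\frac14$. By (8), every entry of $G$ is

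$$1+O\big((\log T)^{-1}+Y^{1/4}C^{-1/8}\big)=1+o(1).$$

To bound the diagonal of $D$, we use Li's estimate [17] that $L(1+\epsilon',\pi\times\tilde\pi)\ll_{\epsilon'}T^{\epsilon'}$ for every $\epsilon'>0$. Move the line of integration in $J$ to $\operatorname{Re}s=\frac12+\epsilon'$, with $\epsilon'$ small in terms of $\epsilon$ and $n$. The coefficients $a_m(\pi,\pi)$ are non-negative, so (8) gives

$$D(\pi,\pi)\ll C^{1/4+\epsilon'/2}L(1+\epsilon',\pi\times\tilde\pi)\ll T^{\varrho/2+\epsilon}.$$

On the other hand, $|\mathcal F|/(e^NY)\ge T^{\varrho/2+2\epsilon-o(1)}$. Thus (2) holds, and Theorem 2.1 gives distinct $\pi,\pi'\in\mathcal F$ with

$$|D(\pi,\pi')|\ge\exp\big((\sqrt2-\epsilon)\mathcal B(e^N)\big).$$

For this pair $\Lambda$ is entire. Moving the line of integration in $J$ to $\operatorname{Re}s=-1$ and using (7), we obtain

$$\Lambda(\tfrac12;\pi,\pi')=J(\pi,\pi')+J(\pi',\pi)=\gamma_0D(\pi,\pi').$$

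By (8) it follows that $|L(\frac12,\pi\times\tilde\pi')|=(1+o(1))|D(\pi,\pi')|$. This contradicts the assumption that $\pi$ is isolated. $\square$

## 4. Pairs of holomorphic cusp forms: Proof of Theorem 2

For $f,g\in H_k$ we have

$$L(s,f\times g)=\zeta(2s)\sum_{m\ge1}\frac{\lambda_f(m)\lambda_g(m)}{m^s},\qquad\gamma(s)=(2\pi)^{-2s}\Gamma(s)\Gamma(s+k-1).$$

The product $\gamma(s)L(s,f\times g)$ is invariant under $s\mapsto1-s$, and it is entire when $f\ne g$. Take $\epsilon$ small, put $N=(\frac12-3\epsilon)\log k$, and let $\delta$ and $Y$ be as in Theorem 2.1.

The Eichler–Selberg trace formula (see [22]) gives, with an absolute constant $A_0$,

$$\sum_{f\in H_k}\lambda_f(m^2)=\frac{k-1}{12m}+O(m^{A_0}).$$

Here $X_p=\lambda_f(p^2)$, which is bounded by Deligne's theorem, and $X_pX_q=\lambda_f(p^2q^2)$ for $p\ne q$. So by Lemma 2.5, all but $o(k)$ forms satisfy (1) for $N\le u\le N^2$.

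Define $G_x$ as in Lemma 3.1, with the present $\gamma$. Now $G_x$ is a number independent of $f$ and $g$. The inverse Mellin transform of $\gamma$ is the multiplicative convolution of two positive functions. As in the last step of Lemma 3.1, it follows that $G_x$ is positive and decreasing in $x$. Put

$$D=\frac2{\gamma(\frac12)}\sum_{m\ge1}\frac{a_mG_m}{\sqrt m}.$$

By the functional equation, $D(f,g)=L(\frac12,f\times g)$ for $f\ne g$, and this number is real.

Stirling's formula gives $\gamma(\frac12+s)\ll\gamma(\frac12)k^{\operatorname{Re}s}e^{O(|s|)}$ for $-\frac14\le\operatorname{Re}s\le1$. Moving the lines of integration as in Section 3 and using Deligne's bound, we find

$$G_Y=(1+o(1))\gamma(\tfrac12),\qquad D(f,f)\ll k^{1/2+\epsilon}.$$

Hence (2) holds, with $G=1$, on any set of at least $k^{1-\epsilon}$ forms. By Theorem 2.1, fewer than $k^{1-\epsilon}$ of the forms $f$ satisfying (1) can lack a partner $g\ne f$ with

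$$L(\tfrac12,f\times g)\ge\exp\big((2-\epsilon)\mathcal B(e^N)\big).$$

Since $\mathcal B(e^N)\sim\sqrt{\frac12-3\epsilon}\ \mathcal B(k)$ and $\epsilon$ is arbitrary, Theorem 2 follows. $\square$

## 5. Arbitrary families: Proof of Theorem 3

The conductors may now be too large for an approximate functional equation, so we use a short smoothed sum. Let $0<\epsilon<\frac1{12}$, and put

$$N=(1-6\epsilon)\log M,\qquad\Delta=\epsilon\log M.$$

Let $\delta$ and $Y$ be as in Theorem 2.1. By hypothesis, (1) holds for $2N\le u\le N^2$.

For distinct $\pi,\pi'\in\mathcal F$, the function $L(s,\pi\times\tilde\pi')$ is entire. The convexity bound, together with the bound of [9] for conductors of pairs, gives

$$L(\sigma+it,\pi\times\tilde\pi')\ll\big(M(1+|t|)\big)^B\qquad(\sigma\ge\tfrac12),\tag9$$

where $B$ depends only on $n$ and $A$.

Let $r=\lceil(B+1)\log M\rceil$. Let $w$ be the indicator function of $[-2\Delta,2\Delta]$, convolved $r$ times with the uniform probability density on $[-\Delta/r,\Delta/r]$. Similar weights are used in [5]. Then $0\le w\le1$, with $w=1$ on $[-\Delta,\Delta]$ and $w=0$ outside $[-3\Delta,3\Delta]$. Its transform is

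$$\widehat w(s)=\int_{-\infty}^\infty w(v)e^{sv}\,dv=\frac{2\sinh(2\Delta s)}s\Big(\frac{\sinh(\Delta s/r)}{\Delta s/r}\Big)^r.$$

Put

$$D=\sum_{m\ge1}\frac{a_m}{\sqrt m}\,w(\log m)=\frac1{2\pi i}\int_{(2)}L(\tfrac12+s,\pi\times\tilde\pi')\,\widehat w(s)\,ds.$$

Since $Y\le e^\Delta$, Lemma 2.2 gives $D\succeq\sum_{m\le Y}a_m/\sqrt m$. It also gives, for large $M$,

$$D(\pi,\pi)\le\sum_{m\le M^{3\epsilon}}\sqrt m\,d_{n^2}(m)\le M^{5\epsilon}\le\frac M{e^NY}.$$

So Theorem 2.1 applies with $G=1$. It provides distinct $\pi,\pi'$ with

$$|D(\pi,\pi')|\ge\exp\Big(\Big(\frac2{\sqrt\kappa}-\epsilon\Big)\mathcal B(e^N)\Big).\tag{10}$$

For this pair, move the line of integration to $\operatorname{Re}s=0$. Put $t_0=er/\Delta$, which is bounded in terms of $n$, $A$ and $\epsilon$. We have

$$|\widehat w(it)|\le4\Delta\min\Big(1,\Big(\frac{t_0}{e|t|}\Big)^r\Big).$$

By (9), the range $|t|>t_0$ contributes $\ll\Delta M^Be^{-r}\ll1$. Therefore

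$$|D(\pi,\pi')|\ll1+(\log M)\max_{|t|\le t_0}|L(\tfrac12+it,\pi\times\tilde\pi')|.$$

Combining this with (10) and adjusting $\epsilon$, we obtain Theorem 3. $\square$

*Proof of the Corollary.* By [8], each $E_a$ corresponds to a self-dual cuspidal representation of $GL_2$, of conductor $O(X^4)$. At every odd prime $p$ the given model has good or multiplicative reduction, so

$$\lambda_a(p)=-\frac1{\sqrt p}\sum_{x\bmod p}\Big(\frac{x(x-1)(x-a)}p\Big).$$

The sum over $a$ modulo $p$ of $\big(\frac{(x-a)(y-a)}p\big)$ equals $p-1$ if $x\equiv y$, and $-1$ otherwise. Hence the mean of $\lambda_a(p)^2$ over $a$ modulo $p$ is $(p^2-2p-1)/p^2$.

Put $M=\lfloor X/100\rfloor$ and $N=\log M$. By Hasse's bound and the Chinese remainder theorem, Lemma 2.5 applies to the list $2\le a\le X$. So all but $o(X)$ of the curves satisfy (1) for $N\le u\le N^2$.

An isogeny class over $\mathbb Q$ contains at most eight curves [16], and each $j$-invariant arises from at most six values of $a$. We may therefore choose $M$ pairwise non-isogenous curves satisfying (1), and apply the self-dual case of Theorem 3. $\square$

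## References

1. C. Aistleitner, *Lower bounds for the maximum of the Riemann zeta function along vertical lines*, Math. Ann. **365** (2016), 473–496.
2. C. Bachoc, Y. Ben-Haim and S. Litsyn, *Bounds for codes in products of spaces, Grassmann and Stiefel manifolds*, IEEE Trans. Inform. Theory **54** (2008), 1024–1035.
3. A. Barg and D. Nogin, *Spectral approach to linear programming bounds on codes*, Probl. Inf. Transm. **42** (2006), 77–89.
4. V. Blomer, *Period integrals and Rankin–Selberg $L$-functions on $GL(n)$*, Geom. Funct. Anal. **22** (2012), 608–620.
5. A. Bondarenko, P. Darbar, M. V. Hagen, W. Heap and K. Seip, *A dichotomy for extreme values of zeta and Dirichlet $L$-functions*, arXiv:2302.08285.
6. A. Bondarenko and K. Seip, *Large greatest common divisor sums and extreme values of the Riemann zeta function*, Duke Math. J. **166** (2017), 1685–1701.
7. R. de la Bretèche and G. Tenenbaum, *Sommes de Gál et applications*, Proc. Lond. Math. Soc. **119** (2019), 104–134.
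8. C. Breuil, B. Conrad, F. Diamond and R. Taylor, *On the modularity of elliptic curves over $\mathbb Q$: wild 3-adic exercises*, J. Amer. Math. Soc. **14** (2001), 843–939.
9. C. J. Bushnell and G. Henniart, *An upper bound on conductors for pairs*, J. Number Theory **65** (1997), 183–196.
10. P. Darbar and G. Maiti, *Large values of quadratic Dirichlet $L$-functions*, Math. Ann. (2025).
11. P. Delsarte, J.-M. Goethals and J. J. Seidel, *Spherical codes and designs*, Geom. Dedicata **6** (1977), 363–388.
12. D. W. Farmer, S. M. Gonek and C. P. Hughes, *The maximum size of $L$-functions*, J. Reine Angew. Math. **609** (2007), 215–236.
13. É. Fouvry, E. Kowalski and Ph. Michel, *Counting sheaves using spherical codes*, Math. Res. Lett. **20** (2013), 305–323.
14. H. Jacquet, I. I. Piatetski-Shapiro and J. A. Shalika, *Rankin–Selberg convolutions*, Amer. J. Math. **105** (1983), 367–464.
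15. G. A. Kabatiansky and V. I. Levenshtein, *Bounds for packings on a sphere and in space*, Probl. Inf. Transm. **14** (1978), 1–17.
16. M. A. Kenku, *On the number of $\mathbb Q$-isomorphism classes of elliptic curves in each $\mathbb Q$-isogeny class*, J. Number Theory **15** (1982), 199–202.
17. X. Li, *Upper bounds on $L$-functions at the edge of the critical strip*, Int. Math. Res. Not. (2010), 727–755.
18. J. D. Lichtman and A. Pascadi, *Density theorems for $GL_n$ via Rankin–Selberg $L$-functions*, arXiv:2408.13682.
19. J. Matz and N. Templier, *Sato–Tate equidistribution for families of Hecke–Maass forms on $SL(n,\mathbb R)/SO(n)$*, Algebra Number Theory **15** (2021), 1343–1428.
20. Z. Rudnick and P. Sarnak, *Zeros of principal $L$-functions and random matrix theory*, Duke Math. J. **81** (1996), 269–322.
21. I. J. Schoenberg, *Positive definite functions on spheres*, Duke Math. J. **9** (1942), 96–108.
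22. J.-P. Serre, *Répartition asymptotique des valeurs propres de l'opérateur de Hecke $T_p$*, J. Amer. Math. Soc. **10** (1997), 75–102.
23. K. Soundararajan, *Extreme values of zeta and $L$-functions*, Math. Ann. **342** (2008), 467–486.
24. *Large values of Rankin–Selberg $L$-functions on the critical line*, preprint, arXiv:2612.38129.
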